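\documentclass[aps,pre,onecolumn,a4paper]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\K}{\mathsf{K}}

\begin{document}

\title{The current of the open ASEP beyond perturbation theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Q-operator construction of Lazarescu and Pasquier gives the cumulant generating function $E_L(\mu)$ of the current in the open ASEP as an expansion around $\mu=0$. We go beyond that neighbourhood. In the maximal current phase, we show that their integral equation is uniquely solvable for every $\mu>0$ and gives $E_L(\mu)$ exactly at any size $L$. For arbitrary boundary rates and every real $\mu$, we then prove that $E_L(\mu)$ converges to an explicit function as $L\to\infty$. This establishes a conjecture of de Gier and Essler, the large deviation function predicted by Bodineau and Derrida, and the dynamical phase diagram of the model. We also find the limit of $E_L(mL)/L$, which governs currents larger than the maximal one.
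\end{abstract}

\maketitle

The asymmetric simple exclusion process (ASEP) between two reservoirs is a standard testing ground for statistical physics far from equilibrium. In a chain of $L$ sites, the probability of sustaining an atypical current $j$ for a long time $t$ decays as ${\rm e}^{-tI_L(j)}$. The function $I_L$ is the Legendre transform of the dominant eigenvalue $E_L(\mu)$ of a deformed Markov matrix. On a ring, this eigenvalue was obtained by Bethe Ansatz \cite{DL,Prolhac}. For the open chain, a parametric formula was conjectured in \cite{LM,GLMV} and derived by Lazarescu and Pasquier \cite{LP} from a Q-operator. It has since been used for the KPZ equation on an interval \cite{BLD}. That formula describes a neighbourhood of $\mu=0$ at fixed $L$, and so gives the cumulants of the current. The large deviations of a long chain require $\mu$ of order $1$, or even of order $L$.

In that range there are precise predictions, but to our knowledge no proof. Bodineau and Derrida \cite{BD} computed $I_L$ for a large system by taking the strong drift limit of the weakly asymmetric model, and noted that a microscopic derivation was missing. De Gier and Essler \cite{dGE} conjectured the limit of $E_L(\mu)$ in the low and high density phases from the Bethe equations at special values of $\mu$. Lazarescu \cite{Laz} combined these approaches with asymptotics of the cumulants to describe a full dynamical phase diagram. The closest rigorous results concern the infinite line, where slow currents from a step initial condition were treated by Johansson \cite{Joh} and by Das and Zhu \cite{DZ}.

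We prove three results. First, the formula of \cite{LP} holds for all $\mu>0$ in the maximal current phase, at every size (eq.~(\ref{exact})). Secondly, $E_L(\mu)$ converges to the predicted function for all real $\mu$ and all boundary rates (eq.~(\ref{main})). Thirdly, $E_L(mL)/L$ converges for all $m>0$ to a limit which does not depend on the boundaries (eq.~(\ref{ext})). The first and third results take the local formula of \cite{LP} as an input. The second is independent of it. Its main new ingredient is a sum of two matrix product states, neither of which is an eigenvector, but each of which absorbs the boundary error of the other.

Section I deals with a finite system: it contains the extension of the exact formula, and the tools needed later. Section II takes the large size limit and ends with a summary of the results. The longer verifications are in the appendices.

\section{Finite system}

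Particles jump to the right at rate $1$ and to the left at rate $q\in[0,1)$. They enter and leave site $1$ at rates $\alpha>0$ and $\gamma\geq0$, and they leave and enter site $L$ at rates $\beta>0$ and $\delta\geq0$. Configurations are written $\tau\in\{0,1\}^L$, and $|\tau|$ is their number of particles. The deformed Markov matrix is $M_\mu=m^{(0)}+\sum_{i=1}^{L-1}M^{(i)}+m^{(L)}$, with
\[
m^{(0)}=\begin{bmatrix}-\alpha&\gamma{\rm e}^{-\mu}\\ \alpha{\rm e}^{\mu}&-\gamma\end{bmatrix},\qquad
M^{(i)}=\begin{bmatrix}0&0&0&0\\0&-q&1&0\\0&q&-1&0\\0&0&0&0\end{bmatrix},\qquad
m^{(L)}=\begin{bmatrix}-\delta&\beta\\ \delta&-\beta\end{bmatrix}.
\]
If $N_t$ is the net number of particles received from the left reservoir, the Perron eigenvalue of $M_\mu$ and the large deviation function are
\[
E_L(\mu)=\lim_{t\to\infty}\frac1t\log\EE\,{\rm e}^{\mu N_t},\qquad I_L(j)=\sup_\mu\,[\mu j-E_L(\mu)].
\]
The function $E_L$ is convex. It is also real analytic, since the Perron eigenvalue is simple.

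We set $\kappa=1-q$ and use the standard parameters $a,b\geq0$ and $\tilde a,\tilde b\in(-1,0]$ defined by
\[
\alpha=\frac{\kappa}{(1+a)(1+\tilde a)},\quad \gamma=-a\tilde a\,\alpha,\qquad
\beta=\frac{\kappa}{(1+b)(1+\tilde b)},\quad \delta=-b\tilde b\,\beta .
\]
We call $(a,\tilde a)$ the entry parameters and $(b,\tilde b)$ the exit parameters. The notation $E_L(\mu;a,b)$ means that $\tilde a$ and $\tilde b$ are kept fixed. Three functions will appear throughout:
\[
r(y)=\frac1{1+y},\qquad s(y)=\frac{(1+y)^2}{y},\qquad
\phi(\mu,a)=r(a{\rm e}^{-\mu})-r(a)=\frac{a({\rm e}^\mu-1)}{(1+a)({\rm e}^\mu+a)} .
\]
We will use the classical limit of the stationary current \cite{Lig,Sas,USW}:
\begin{equation}\label{J}
\lim_{L\to\infty}E_L'(0)=\frac{\kappa}{s(\max(a,b,1))}.
\end{equation}

\subsection{Reflection and duality}

Conjugating $M_\mu$ by the diagonal matrix ${\rm e}^{\mu|\tau|}$ moves the deformation to the right boundary. Reflecting the chain and exchanging particles with holes then shows that $E_L$ is invariant under $(a,\tilde a)\leftrightarrow(b,\tilde b)$.

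Transposition gives a second symmetry. Let $a,b>0$, and let $G$ be diagonal with entries $b^{|\tau|}$. We check in appendix \ref{AppA1} that
\begin{equation}\label{transp}
G\,M_\mu^{T}\,G^{-1}=\kappa\,[1-r(a)-r(b)]+M^* .
\end{equation}
Here $M^*$ describes an ASEP running from right to left, with entry parameters $(1/b,\tilde b)$, exit parameters $(1/a,\tilde a)$, and deformation $\mu-\log ab$ at its exit. Therefore
\begin{equation}\label{dual}
\boxed{E_L(\mu;a,b)=\kappa\,[1-r(a)-r(b)]+E_L(\mu-\log ab;\,1/a,1/b).}
\end{equation}
If ${\rm e}^\mu=ab$, the columns of $M^*$ sum to zero. The product vector $b^{|\tau|}$ is then the Perron vector of $M_\mu$, and we recover the known identity
\begin{equation}\label{prod}
E_L(\mu;a,{\rm e}^\mu/a)=\kappa\,\phi(\mu,a).
\end{equation}

\subsection{The integral equation for all positive $\mu$}

Assume here that $a,b<1$. We write $\langle f\rangle$ for the mean of $f$ on the unit circle, where $s({\rm e}^{i\theta})=4\cos^2(\theta/2)$. With $(x)_\infty=\prod_{k\geq0}(1-q^kx)$, let
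\[
F=s^LF_0,\qquad F_0(x)=\left|\frac{(x^2)_\infty}{(ax)_\infty(\tilde ax)_\infty(bx)_\infty(\tilde bx)_\infty}\right|^2 .
\]
On the circle, $F_0$ is continuous and vanishes only at $x=\pm1$. Let $\K$ be the operator which kills constants and multiplies $x^n$ by $q^{|n|}/(1-q^{|n|})$ for $n\neq0$. It is a convolution with a smooth kernel, and it is positive semidefinite. Consider the equation
\begin{equation}\label{NLIE}
w=\log\bigl(1+BF\,{\rm e}^{-\K w}\bigr).
\end{equation}
The result of \cite[section II.E]{LP}, in which $w$ is written $-2W$ and $B$ has the opposite sign, is the following. For $|B|$ small enough, the solution $w_B$ which vanishes at $B=0$ satisfies $E_L(\frac12\langle w_B\rangle)=\frac\kappa2\langle w_B/s\rangle$.

For $B>0$, eq.~(\ref{NLIE}) has the convex structure of the Yang--Yang equation \cite{YY}. We use this in appendix \ref{AppB} to prove three facts:
\begin{itemize}
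\item for every $B>0$, there is exactly one real continuous solution $w_B$;
\item $\langle w_B\rangle$ and $\langle w_B/s\rangle$ are real analytic in $B$;
\item $B\mapsto\langle w_B\rangle$ is an increasing bijection of $(0,\infty)$ onto itself.
\end{itemize}
Both sides of the identity of \cite{LP} are thus analytic on $(0,\infty)$. They agree for small $B$, so they agree everywhere. For all $L\geq1$ and $a,b<1$, every $\mu>0$ therefore corresponds to exactly one $B>0$, and
\begin{equation}\label{exact}
\boxed{\boxed{\mu=\tfrac12\langle w_B\rangle,\qquad E_L(\mu)=\tfrac\kappa2\langle w_B/s\rangle .}}
\end{equation}
Through (\ref{dual}), this also gives $E_L(\mu)$ for all $a,b>1$ and $\mu>\log ab$.

\subsection{Height function and comparison inequalities}

We recall the usual monotone coupling (see \cite{Lig,GNS}). Number the bonds from $0$ to $L$ and set $h_t(i)=N_t-\sum_{k\leq i}\tau_k(t)$. Each bond carries a Poisson clock for right jumps and one for left jumps, which act respectively by
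\[
h(i)\to\min\{h(i-1),\,h(i+1)+1\},\qquad h(i)\to\max\{h(i-1)-1,\,h(i+1)\}.
\]
At bonds $0$ and $L$, the missing neighbour is omitted. These maps preserve the order of height functions. The first never lowers $h$, and the second never raises it. Since $|h_t(i)-N_t|\leq L$, any bond can be used to define $E_L$. We draw four consequences.

\emph{Monotonicity.} Increasing $a$ at fixed $\tilde a$ decreases $\alpha$ and does not decrease $\gamma$, so it lowers the heights. The same holds for $b$. Hence
\begin{equation}\label{mono}
E_L(\mu;a,b)\ \text{is non-decreasing in $a$ and $b$ if $\mu<0$, and non-increasing if $\mu>0$.}
\end{equation}

\emph{Finite time bounds.} Among profiles with a given value of $h(x)$, the highest is the step in which exactly the sites $1,\dots,x$ are occupied. Write $\EE_x$ for the process started from it, so that $\EE_0$ starts from the empty chain, and put
\[
g_L(t,x)=\frac1t\log\EE_x\,{\rm e}^{\mu(h_t(x)-h_0(x))}.
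\]
The Markov property at times $t,2t,\dots$ gives, for every $t>0$ and every $x$,
\begin{equation}\label{step}
E_L(\mu)\geq g_L(t,x)\quad\text{if }\mu<0,\qquad\qquad E_L(\mu)\leq g_L(t,x)\quad\text{if }\mu>0 .
\end{equation}

\emph{Locality.} A change made at distance $n$ from $x$ can affect $h_t(x)$ only if $n$ neighbouring clocks ring in order, which has probability $O((Ct)^n/n!)$. Moreover $|h_t(x)-h_0(x)|$ is bounded by a Poisson variable. At fixed $t$, the effect of such a change on $g_L(t,x)$ thus vanishes as $n\to\infty$.

\emph{Cutting.} Choose disjoint intervals of $\ell+1$ bonds. Turn each into a chain of $\ell$ sites driven by the same clocks. At an end which is not an end of the whole system, ignore the left jumps and omit the outer neighbour. Such an end is a one-way reservoir of rate $1$, with parameters $(0,-q)$. The small chains are independent, and their heights dominate those of the large one. If $E_\ell^{(k)}$ is the eigenvalue of the $k$-th chain, it follows that
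\begin{equation}\label{cut}
E_L\Bigl(\sum_k\mu_k\Bigr)\leq\sum_kE^{(k)}_\ell(\mu_k)\qquad\text{whenever all }\mu_k\geq0 .
\end{equation}

\subsection{Matrix Ansatz away from $\mu=0$}

We use a representation of the algebra of \cite{DEHP} on polynomials in one variable. It is an infinite version of the bidiagonal representations of \cite{MS}. With $\omega(y)=(1-by)(1-\tilde by)$, define
\[
(X_0f)(y)=(1+y)f(y),\qquad (X_1f)(y)=\frac{(1+y)f(y)-\omega(y)f(qy)}{y}.
\]
Direct substitution gives
\begin{equation}\label{alg}
X_1X_0-qX_0X_1=\kappa(X_0+X_1),\qquad(\beta X_1-\delta X_0)1=\kappa .
\end{equation}
By induction on $k$, these relations express $X_1X_0^k1$ as a non-zero combination of the $X_0^l1=(1+y)^l$ with non-negative coefficients. Consequently
\[
\psi_\tau=X_{\tau_1}\cdots X_{\tau_L}1
\]
is a non-zero polynomial in $1+y$ with non-negative coefficients.

Let $a>0$ and $z=a{\rm e}^{-\mu}$. The vector $\psi(z)$ fails to be an eigenvector only at the left boundary. We show in appendix \ref{AppA2} that
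\begin{equation}\label{defect}
\boxed{\bigl[(M_\mu-\kappa\phi(\mu,a))\,\psi(z)\bigr]_\tau=\epsilon_{\tau_1}\,\omega(z)\,\psi_{\tau_2\dots\tau_L}(qz),}
\end{equation}
where $\epsilon_0=\alpha\tilde a$ and $\epsilon_1=(\kappa\phi(\mu,a)+\gamma)/z$.

The right-hand side vanishes if $\mu=\tilde a=0$. So $\psi(y)$ is the stationary state for entry parameters $(y,0)$, including $y=0$ by continuity. Its normalisation $Z_L=(X_0+X_1)^L1$ satisfies
\begin{equation}\label{Zrec}
Z_{L+1}(y)=s(y)Z_L(y)-\frac{\omega(y)}{y}Z_L(qy).
\end{equation}
The stationary current is $\kappa Z_{L-1}(y)/Z_L(y)$, so (\ref{J}) gives
\begin{equation}\label{Zgrowth}
\lim_{L\to\infty}Z_L(y)^{1/L}=s(\max(y,b,1))\qquad(y\geq0).
\end{equation}

\section{Large size limit}

All rates are now fixed and $L\to\infty$. Put
\[
c=\max(a,b),\qquad A=\max(c,1),\qquad A'=\max(\min(a,b),1),
\]
and define
\begin{equation}\label{calE}
\mathcal E(\mu)=\begin{cases}
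\phi(\mu,c)&\text{if }{\rm e}^\mu\leq\min(c^2,A/A'),\\[2pt]
\tanh(\mu/4)&\text{if }c^2\leq{\rm e}^\mu\leq1,\\[2pt]
2r\bigl(\sqrt{AA'}\,{\rm e}^{-\mu/2}\bigr)-r(A)-r(A')&\text{if }A/A'\leq{\rm e}^\mu\leq AA',\\[2pt]
1-r(A)-r(A')+\frac14(\mu-\log AA')&\text{if }{\rm e}^\mu\geq AA'.
\end{cases}
\end{equation}
These ranges cover the real line, and $\mathcal E$ is continuously differentiable. We first prove three estimates, and then combine them to show that $E_L\to\kappa\mathcal E$. Finally we treat $\mu$ of order $L$.

\subsection{A sum of two matrix product states}

Assume that ${\rm e}^\mu<\min(1,ab)$. Constants in this subsection do not depend on $L$ or $\tau$.

The point $z=a{\rm e}^{-\mu}$ is larger than $1/b$, so $\omega(z)<0$, whereas $\omega(1/b)=0$. On the polynomials $\psi_\tau$, we thus have $(X_1f)(y)\geq(1+1/y)f(y)$ at $y=z$, with equality at $y=1/b$. It follows that
\[
\psi_\tau(z)\geq(1+z)^Lz^{-|\tau|},\qquad\psi_\tau(1/b)=(1+1/b)^Lb^{|\tau|},
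\]
and that $\psi_{\tau_2\dots\tau_L}\leq\psi_\tau$ at both points.

Since $qz<z$, every small enough $\nu>0$ satisfies $1+qz\leq(1+z)^{1-\nu}(1+1/b)^\nu$. H\"older's inequality, applied to the expansion in powers of $1+y$, then gives
\[
\psi_{\tau_2\dots\tau_L}(qz)\leq\psi_\tau(z)^{1-\nu}\,\psi_\tau(1/b)^\nu .
\]
Setting $u=\psi(z)$ and using (\ref{defect}), we obtain the entrywise bounds
\begin{equation}\label{ubounds}
u\geq(1+z)^Lz^{-|\tau|},\qquad
\bigl|(M_\mu-\kappa\phi(\mu,a))u\bigr|\leq C\,u^{1-\nu}\bigl[(1+1/b)^Lb^{|\tau|}\bigr]^\nu .
\end{equation}

Let $u'$ be the same vector for the chain with its two boundaries exchanged. Let $\bar\tau$ be $\tau$ reflected, with particles and holes exchanged, so that $|\bar\tau|=L-|\tau|$. For $v_\tau={\rm e}^{\mu|\tau|}u'_{\bar\tau}$, the bounds (\ref{ubounds}) become
\begin{equation}\label{vbounds}
v\geq(1+{\rm e}^\mu/b)^Lb^{|\tau|},\qquad
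\bigl|(M_\mu-\kappa\phi(\mu,b))v\bigr|\leq C\,v^{1-\nu}\bigl[(1+a)^Lz^{-|\tau|}\bigr]^\nu ,
\end{equation}
where we take $\nu$ small enough for both chains.

The product vector which bounds each error is the one which bounds the other state from below. The bracket in (\ref{ubounds}) is at most $\xi_1^Lv$, and the bracket in (\ref{vbounds}) is at most $\xi_2^Lu$, with
\[
\xi_1=\frac{1+b}{{\rm e}^\mu+b},\qquad\xi_2=\frac{{\rm e}^\mu(1+a)}{{\rm e}^\mu+a},\qquad
1-\xi_1\xi_2=\frac{(1-{\rm e}^\mu)(ab-{\rm e}^\mu)}{({\rm e}^\mu+a)({\rm e}^\mu+b)}>0 .
\]
Take $\lambda=(\xi_1/\xi_2)^{L/2}$ and $\Psi=u+\lambda v$. The errors of $u$ and of $\lambda v$ are then each at most $C(\xi_1\xi_2)^{\nu L/2}\Psi$. Since $ab>{\rm e}^\mu$ and $\mu<0$, the larger of $\phi(\mu,a)$ and $\phi(\mu,b)$ is $\phi(\mu,c)$. Therefore
\[
M_\mu\Psi\leq\bigl[\kappa\phi(\mu,c)+2C(\xi_1\xi_2)^{\nu L/2}\bigr]\Psi .
\]
Pairing with the positive left Perron vector bounds $E_L$ from above.

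For a lower bound, suppose $a=c$ and decrease $b$ to ${\rm e}^\mu/a$, using (\ref{mono}) and (\ref{prod}). We conclude that
\begin{equation}\label{two}
\boxed{0\leq E_L(\mu)-\kappa\phi(\mu,c)\leq2C(\xi_1\xi_2)^{\nu L/2}\qquad\text{if }{\rm e}^\mu<\min(1,ab).}
\end{equation}

\subsection{A single boundary}

Assume now that $a>0$ and $z=a{\rm e}^{-\mu}>\max(1,1/a)$. We look for a bound which holds whatever the right reservoir is. As in \cite{EJS,LS}, we start from a product measure for which an exponential moment is exactly known.

First take the exit parameters $(1/z,0)$. The matrix $M^*$ in (\ref{transp}) is then stochastic, with entry parameters $(z,0)$ and exit parameters $(1/a,\tilde a)$. Start this dual chain from the product measure $\pi\propto z^{-|\tau|}$, and let $p_t$ be the probability that it is empty at time $t$. Exponentiating (\ref{transp}) gives
\begin{equation}\label{ratio}
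\EE_0\,{\rm e}^{\mu N_t}={\rm e}^{t\kappa\phi(\mu,a)}\,\frac{p_t}{p_0}.
\end{equation}

The measure $\pi$ would be stationary for the dual chain if its exit parameters were $(1/z,\tilde a)$. If $\mu<0$, then $1/a>1/z$, so the actual exit removes particles more slowly and injects them at least as fast. The law at time $t$ then dominates $\pi$ in the sitewise order. By attractiveness, it increases with $t$ \cite{Lig}. The inequalities are reversed if $\mu>0$. Hence
\begin{equation}\label{pmono}
p_t\geq p_\infty\quad\text{if }\mu<0,\qquad\qquad p_t\leq p_\infty\quad\text{if }\mu>0 .
\end{equation}

Let $Z_L$ and $\omega$ be built from the exit parameters $(1/a,\tilde a)$. We have $p_\infty=(1+z)^L/Z_L(z)$ and $p_0=(z/(1+z))^L$, so that
\[
\frac{p_\infty}{p_0}=\frac{s(z)^L}{Z_L(z)} .
\]
Since $z>\max(qz,1/a,1)$, eq.~(\ref{Zgrowth}) shows that $Z_L(qz)/Z_L(z)$ is exponentially small. By (\ref{Zrec}), the positive numbers $Z_{L+1}(z)/(s(z)Z_L(z))$ tend to $1$ exponentially fast. So $p_\infty/p_0$ converges, as $L\to\infty$, to some $R\in(0,\infty)$.

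Now restore an arbitrary right reservoir. By locality, this changes $g_L(t,0)$ by $o(1)$ at fixed $t$. Equations (\ref{step}), (\ref{ratio}) and (\ref{pmono}) bound $\liminf E_L$ from below if $\mu<0$, and $\limsup E_L$ from above if $\mu>0$, by $\kappa\phi(\mu,a)+t^{-1}\log R$. Letting $t\to\infty$, we find that for $a{\rm e}^{-\mu}>\max(1,1/a)$,
\begin{equation}\label{single}
\boxed{\liminf_{L\to\infty}E_L(\mu)\geq\kappa\phi(\mu,a)\ \text{ if }\mu<0,\qquad
\limsup_{L\to\infty}E_L(\mu)\leq\kappa\phi(\mu,a)\ \text{ if }\mu>0 .}
\end{equation}

\subsection{An anti-shock in the bulk}

The current can also be reduced far from both reservoirs. Let $H(t)$ be the current through the origin for the ASEP on $\mathbb Z$ with step initial condition. For $0<y<1$,
\[
\lim_{t\to\infty}\frac1t\log\mathbb P\Bigl(H(t/\kappa)<\frac t4(1-y)\Bigr)=-\sqrt y+(1-y)\,{\rm artanh}\sqrt y .
\]
This is \cite[Theorem 1.2]{DZ} for $q>0$. For $q=0$ it is due to \cite{Joh}, and the appendix of \cite{DZ} puts it in this form.

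Let $\mu<0$, and choose $\sqrt y=\tanh(|\mu|/4)$. Restricting the expectation to the event above gives
\[
\liminf_{t\to\infty}\frac1t\log\EE\,{\rm e}^{\mu H(t)}\geq\kappa\tanh(\mu/4).
\]
By locality, $g_L(t,\lfloor L/2\rfloor)$ tends to $t^{-1}\log\EE\,{\rm e}^{\mu H(t)}$ as $L\to\infty$. So (\ref{step}) yields, for all boundary rates,
\begin{equation}\label{anti}
\boxed{\liminf_{L\to\infty}E_L(\mu)\geq\kappa\tanh(\mu/4)\qquad\text{if }\mu<0 .}
\end{equation}

\subsection{The limit at fixed $\mu$}

By reflection, we may assume $a\geq b$. The case $\mu=0$ is trivial.

\subsubsection{Negative $\mu$}

Since $\phi(\mu,{\rm e}^{\mu/2})=\tanh(\mu/4)$, the first two lines of (\ref{calE}) read $\mathcal E(\mu)=\phi(\mu,y_0)$ with $y_0=\max(a,{\rm e}^{\mu/2})$. For any $y>y_0$ we have ${\rm e}^\mu<\min(1,y^2)$, so (\ref{mono}) and (\ref{two}) give
\[
E_L(\mu;a,b)\leq E_L(\mu;y,y)=\kappa\phi(\mu,y)+o(1).
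\]
Letting $y\downarrow y_0$ proves the upper bound.

If $a\leq{\rm e}^{\mu/2}$, the matching lower bound is (\ref{anti}). If $a>{\rm e}^{\mu/2}$, then $a{\rm e}^{-\mu}>\max(1,1/a)$, and it is (\ref{single}).

\subsubsection{Positive $\mu$: lower bound}

Suppose first that $a\geq b>1$ and $0<\mu<\log ab$. Then $\mu'=\mu-\log ab$ is negative. By (\ref{dual}) and the previous case,
\[
\frac{E_L(\mu)}\kappa\to1-r(a)-r(b)+\phi\bigl(\mu',\max(1/b,{\rm e}^{\mu'/2})\bigr).
\]
If ${\rm e}^\mu\leq a/b$, the maximum is $1/b$ and the limit is $\phi(\mu,a)$. Otherwise, the identity $\tanh(\mu'/4)=2r({\rm e}^{-\mu'/2})-1$ gives the third line of (\ref{calE}). In both cases the limit is $\mathcal E(\mu)$.

The slope of $\mathcal E$ tends to $1/4$ as $\mu\uparrow\log ab$. Each $E_L$ is convex, so it lies above the continuations of its chords. Taking chords just to the left of $\log ab$, we get $\liminf E_L(\mu)\geq\kappa\mathcal E(\mu)$ for $\mu\geq\log ab$ as well.

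For general $a\geq b$, eq.~(\ref{mono}) gives $E_L(\mu;a,b)\geq E_L(\mu;A+\varepsilon,A'+\varepsilon)$. At positive $\mu$, the value $\mathcal E(\mu)$ is a continuous function of $A$ and $A'$ alone. Letting $\varepsilon\downarrow0$ proves the lower bound in all cases.

\subsubsection{Positive $\mu$: upper bound}

Write $\mu=\mu_1+\mu_2+\mu_3$ with non-negative terms. Suppose that $\mu_1=0$ or ${\rm e}^{\mu_1}<a$, and that $\mu_2=0$ or ${\rm e}^{\mu_2}<b$. Apply (\ref{cut}) with weight $\mu_1$ on an interval at the left end, weight $\mu_2$ on an interval at the right end, and weight $\mu_3/n$ on each of $n$ interior intervals. Let $L\to\infty$, then $n\to\infty$, and then $\ell\to\infty$.

The limit in $n$ turns the interior contribution into $\mu_3$ times the stationary current of one interior chain. That current tends to $\kappa/4$ by (\ref{J}). The two end chains are controlled by (\ref{single}) and its reflection. We obtain
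\[
\limsup_{L\to\infty}\frac{E_L(\mu)}\kappa\leq\phi(\mu_1,A)+\phi(\mu_2,A')+\frac{\mu_3}4 .
\]
By continuity, this holds whenever $0\leq\mu_1\leq\log A$, $0\leq\mu_2\leq\log A'$ and $\mu_3\geq0$. Choose
\[
(\mu_1,\mu_2,\mu_3)=\begin{cases}
(\mu,\,0,\,0)&\text{if }{\rm e}^\mu\leq A/A',\\
(\log(A/z),\,\log(A'/z),\,0),\quad z=\sqrt{AA'}\,{\rm e}^{-\mu/2},&\text{if }A/A'\leq{\rm e}^\mu\leq AA',\\
(\log A,\,\log A',\,\mu-\log AA')&\text{if }{\rm e}^\mu\geq AA'.
\end{cases}
\]
In each case the bound equals $\mathcal E(\mu)$. This completes the proof that $E_L(\mu)\to\kappa\mathcal E(\mu)$.

\subsection{Deformations of order $L$}

The slope of $\mathcal E$ never exceeds $1/4$. To reach currents above $\kappa/4$, we take $\mu_L/L\to m>0$. In appendix \ref{AppC}, we show that there is exactly one pair of a continuous function $U$ on the circle and a real number $\xi$ such that
\begin{equation}\label{obst}
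U=\max(\xi+\log s-\K U,\,0),\qquad\langle U\rangle=2m .
\end{equation}
We also deduce there from (\ref{exact}) that, for $a,b<1$,
\begin{equation}\label{Lambda}
\frac{E_L(\mu_L)}L\to\Lambda(m):=\frac\kappa2\langle U/s\rangle .
\end{equation}
The duality (\ref{dual}) shifts $\mu$ and $E_L$ by constants, so (\ref{Lambda}) also holds for $a,b>1$. By (\ref{mono}), any other case lies between $a=b=0$ and a case with $a,b>1$. So (\ref{Lambda}) holds for all boundary rates.

For $q=0$ we have $\K=0$, and $U$ is supported on an arc $|\theta|\leq\theta_0<\pi$. Integration by parts gives
\begin{equation}\label{tasep}
m=\frac1{2\pi}\int_0^{\theta_0}\theta\tan\frac\theta2\,d\theta,\qquad
\Lambda=\frac1{2\pi}\Bigl(\tan\frac{\theta_0}2-\frac{\theta_0}2\Bigr).
\end{equation}

We will need the behaviour of $\Lambda$ at both ends:
\begin{equation}\label{ends}
\lim_{m\to0}\frac{\Lambda(m)}m=\frac\kappa4,\qquad\lim_{m\to\infty}\frac{\Lambda(m)}m=\infty .
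\end{equation}
As $m\to0$, the term $\K U$ tends to $0$ uniformly, and $\langle U\rangle\to0$ forces $\limsup\xi\leq-\log4$. So $s\to4$ uniformly on the support of $U$, which gives the first limit.

For $q=0$, the second limit follows from (\ref{tasep}), where $d\Lambda/dm=\tan(\theta_0/2)/(2\theta_0)$. Turning on $q$ at fixed boundary rates raises the off-diagonal entries of $M_\mu$ and lowers the diagonal ones by at most $qL$. Thus $\Lambda\geq\Lambda|_{q=0}-q$, and the second limit holds in general.

\subsection{Summary - Dynamical phase diagram of the open ASEP}

Let $0\leq q<1$, $\alpha,\beta>0$ and $\gamma,\delta\geq0$. At finite size, $E_L(\mu)$ is given by (\ref{exact}) for $a,b<1$ and $\mu>0$, and by its dual for $a,b>1$ and $\mu>\log ab$. With no restriction on $a$ and $b$, we have proved
\begin{equation}\label{main}
\boxed{\boxed{\lim_{L\to\infty}E_L(\mu)=(1-q)\,\mathcal E(\mu)\qquad\text{for every }\mu\in\mathbb R,}}
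\end{equation}
\begin{equation}\label{ext}
\boxed{\boxed{\lim_{L\to\infty}\frac{E_L(mL)}L=\Lambda(m)\qquad\text{for every }m>0 .}}
\end{equation}
The four lines of (\ref{calE}) correspond to the low or high density, anti-shock, shock and maximal current regimes of \cite{Laz}. The first line is the formula conjectured in \cite{dGE}, now with its range of validity. The expression $\tanh(\mu/4)$, reported there for the maximal current phase, holds on the range $c^2\leq{\rm e}^\mu\leq1$.

We can now take Legendre transforms. If concave functions converge pointwise on an open interval, and the limit has a non-empty compact set of maximisers in it, then their maxima converge. For $0<j<\kappa/4$, this applies to $\mu j-E_L(\mu)$. Write $j=\kappa z/(1+z)^2$ with $z>1$, and set
\[
\Gamma(z,y)=r(y)-r(z)+\frac z{(1+z)^2}\log\frac yz .
\]
Solving $\kappa\mathcal E'(\mu)=j$ in each range gives
\begin{equation}
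\boxed{\lim_{L\to\infty}I_L(j)=\kappa\times\begin{cases}
\Gamma\bigl(z,\max(c,1/z)\bigr)&\text{if }z\geq c,\\
\Gamma\bigl(z,\max(a,z)\bigr)+\Gamma\bigl(z,\max(b,z)\bigr)&\text{if }z\leq c .
\end{cases}}
\end{equation}
These are the boundary and anti-shock costs predicted in \cite{BD}.

For $j>\kappa/4$, eq.~(\ref{ends}) allows the same argument for $mj-E_L(mL)/L$, and
\begin{equation}
\boxed{\lim_{L\to\infty}\frac{I_L(j)}L=\sup_{m>0}\,[mj-\Lambda(m)]\in(0,\infty).}
\end{equation}
Negative currents follow from these two formulae. If $q\gamma\delta>0$, the Gallavotti--Cohen symmetry \cite{LSp} reads $I_L(-j)=I_L(j)+j\log(\alpha\beta/(\gamma\delta q^{L-1}))$. If $q\gamma\delta=0$, some bond can be crossed in one direction only, and $I_L(j)=\infty$ for $j<0$.

\section{Conclusion}

The formula of Lazarescu and Pasquier holds on the whole half-line $\mu>0$ in the maximal current phase, and it determines the cost of currents above $(1-q)/4$ for all boundary rates. Below that threshold, the large deviations follow from monotonicity, duality and the matrix Ansatz, together with the known result on the infinite line. The argument covers the coexistence line and the boundaries between phases without separate treatment.

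One question is left open. We have not obtained a non-perturbative formula at finite $L$ for every real $\mu$ and every $a,b$. Outside the two regions covered by (\ref{exact}), we expect zeros of the Q-operator to enter the unit disc, and the convexity argument no longer applies. In that range our results are the limits (\ref{main}) and (\ref{ext}), with the exponential error bound (\ref{two}) where it applies.

\appendix

\section{Local identities}

\subsection{Transposition}\label{AppA1}

Let $\overline M^{(i)}$ be $M^{(i)}$ with its two sites exchanged. Comparing entries gives
\[
(M^{(i)})^T=\overline M^{(i)}+\kappa(\tau_{i+1}-\tau_i).
\]
The last terms sum to $\kappa(\tau_L-\tau_1)$, and $G$ commutes with $\overline M^{(i)}$. At the two ends, we use $\kappa r(a)=\alpha(1+\tilde a)$ and $\kappa r(b)=\beta(1+\tilde b)$. With $\mu'=\mu-\log ab$, we find
\begin{align*}
G\bigl[(m^{(0)})^T-\kappa\tau_1+\kappa r(a)\bigr]G^{-1}&=\begin{bmatrix}\alpha\tilde a&\alpha a\,{\rm e}^{\mu'}\\-\alpha\tilde a\,{\rm e}^{-\mu'}&-\alpha a\end{bmatrix},\\
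G\bigl[(m^{(L)})^T+\kappa\tau_L-\kappa+\kappa r(b)\bigr]G^{-1}&=\begin{bmatrix}-\beta b&-\beta\tilde b\\\beta b&\beta\tilde b\end{bmatrix}.
\end{align*}
Since $\alpha a=\kappa/((1+1/a)(1+\tilde a))$ and $-\alpha\tilde a=-(\tilde a/a)\,\alpha a$, the first matrix is an exit with parameters $(1/a,\tilde a)$ and deformation $\mu'$. In the same way, the second is an entry with parameters $(1/b,\tilde b)$. This proves (\ref{transp}).

\subsection{The boundary defect}\label{AppA2}

Let $X$ be the column $(X_0,X_1)$, and let $\hat X=(\kappa,-\kappa)$. The relations (\ref{alg}) say that
\[
M^{(i)}(X\otimes X)=\hat X\otimes X-X\otimes\hat X,\qquad(m^{(L)}X)1=\hat X .
\]
The bulk terms telescope, and the last of them cancels the right boundary. What remains of $M_\mu\psi$ is $(m^{(0)}X+\hat X)_{\tau_1}f$, where $f=\psi_{\tau_2\dots\tau_L}$.

We evaluate this at $z=a{\rm e}^{-\mu}$, where $\gamma{\rm e}^{-\mu}=-\alpha\tilde az$ and $\alpha{\rm e}^\mu=\alpha a/z$. Put $\eta=\omega(z)f(qz)/z$, so that $(1+1/z)f=X_1f+\eta$ at that point. For $\tau_1=0$,
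\[
(-\alpha X_0+\gamma{\rm e}^{-\mu}X_1+\kappa)f=\bigl[\kappa r(z)-\alpha(1+\tilde a)\bigr]X_0f+\alpha\tilde az\,\eta .
\]
For $\tau_1=1$,
\[
(\alpha{\rm e}^\mu X_0-\gamma X_1-\kappa)f=\Bigl[\alpha a-\gamma-\frac{\kappa z}{1+z}\Bigr]X_1f+\Bigl(\alpha a-\frac{\kappa z}{1+z}\Bigr)\eta .
\]
As $\alpha a-\gamma=\kappa a/(1+a)$, both square brackets equal $\kappa\phi(\mu,a)$. This proves (\ref{defect}).

\section{Global solution of the integral equation}\label{AppB}

We work with real continuous functions on the circle. Note that $\langle f\K f\rangle\geq0$, with equality only if $\K f=0$. Any solution of (\ref{NLIE}) with $B>0$ is positive except at $x=\pm1$.

\emph{Uniqueness.} The right-hand side of (\ref{NLIE}) is a non-increasing function of $\K w$ at each point. If $f$ is the difference of two solutions, then $f\K f\leq0$ pointwise. Hence $\K f=0$, and the equation gives $f=0$.

\emph{Local continuation.} At a solution with $B\geq0$, the linearised operator is $1+\sigma\K$, where $\sigma=1-{\rm e}^{-w}\geq0$. If $f+\sigma\K f=0$, then $\langle f\K f\rangle+\langle\sigma(\K f)^2\rangle=0$, so $\K f=0$ and $f=0$. Since $\K$ is compact, $1+\sigma\K$ is invertible. By the analytic implicit function theorem, the solution continues analytically to nearby values of $B$.

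\emph{Existence.} Wherever $w>0$, we have
\[
w+\K w=\log(BF)-\log(1-{\rm e}^{-w})\leq\log(BF)+1/w .
\]
Multiplying by $w$ and averaging gives $\langle w^2\rangle\leq\langle w\rangle\log(1+B\|F\|_\infty)+1$. For bounded $B$, the solutions are thus bounded in $L^2$, and $\K w$ is bounded in $C^1$. By (\ref{NLIE}), they form a precompact set. The set of $B\geq0$ admitting a solution is therefore closed as well as open in $[0,\infty)$. It contains $0$, so it is the whole half-line.

\emph{Analyticity.} The map $B\mapsto w_B$ is analytic by the above. With $\chi(x)=\log(1+x)/x$, we have
\[
w/s=B\,s^{L-1}F_0\,{\rm e}^{-\K w}\,\chi(BF{\rm e}^{-\K w}).
\]
So $\langle w_B/s\rangle$ is analytic too, despite the zero of $s$ at $x=-1$.

\emph{Range of $\mu$.} The function $\dot w=B\,\partial_Bw$ satisfies $\dot w=\sigma g$, with $g=1-\K\dot w$. Therefore
\[
\langle\dot w\rangle=\langle\dot w\,(g+\K\dot w)\rangle=\langle\sigma g^2\rangle+\langle\dot w\K\dot w\rangle>0,
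\]
because $\langle g\rangle=1$ and $\sigma>0$ almost everywhere. If $\langle w_B\rangle$ stayed bounded as $B\to\infty$, then so would $\|\K w_B\|_\infty$. Equation (\ref{NLIE}) would then force $w_B\to\infty$ almost everywhere, contradicting Fatou's lemma. Hence $\langle w_B\rangle$ increases from $0$ to $\infty$.

\section{Large size limit of the integral equation}\label{AppC}

We first prove uniqueness in (\ref{obst}). Let $(U_1,\xi_1)$ and $(U_2,\xi_2)$ be two solutions, and put $f=U_1-U_2$. The map $x\mapsto\max(x,0)$ is non-decreasing and $1$-Lipschitz, so
\[
f^2\leq f\,(\xi_1-\xi_2-\K f)
\]
pointwise. Since $\langle f\rangle=0$, averaging gives $\langle f^2\rangle\leq-\langle f\K f\rangle\leq0$. So $U_1=U_2$, and then $\xi_1=\xi_2$ because $U_1$ is not identically zero.

Now let $a,b<1$ and $\mu_L/L\to m>0$. In (\ref{exact}), write $B={\rm e}^{L\xi_L}$ and $w_B=LU_L$. Then
\begin{equation}\label{UL}
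U_L=\frac1L\log\Bigl(1+F_0\,{\rm e}^{L(\xi_L+\log s-\K U_L)}\Bigr),\qquad\langle U_L\rangle\to2m .
\end{equation}
Since $U_L\geq0$ has bounded mean, $\K U_L$ is bounded in $C^1$. The sequence $\xi_L$ is bounded too, since otherwise (\ref{UL}) would make $\langle U_L\rangle$ tend to $0$ or to $\infty$ along a subsequence.

Any subsequence thus has a further subsequence along which $\xi_L\to\xi$ and $\K U_L\to V$ uniformly. Along it, $U_L$ is uniformly bounded and converges to $U=\max(\xi+\log s-V,0)$ at every $x\neq\pm1$. By dominated convergence, $V=\K U$ and $\langle U\rangle=2m$. So (\ref{obst}) has a solution, and by uniqueness the whole sequence converges to it.

Finally, let $C$ bound $\xi_L-\K U_L$ from above. Where $s\leq{\rm e}^{-C}$, we have
\[
U_L/s\leq L^{-1}F_0\,{\rm e}^{CL}s^{L-1}\leq{\rm e}^C\|F_0\|_\infty .
\]
Elsewhere $1/s$ is bounded. Dominated convergence gives $\langle U_L/s\rangle\to\langle U/s\rangle$, which is (\ref{Lambda}).

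\end{document}
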